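\documentclass[10pt]{amsart}
\usepackage{amsmath,amssymb}

\def\RR{{\mathbb R}}
\def\MM{{\mathbb M}}
\def\Q{{\mathcal Q}}
\def\CC{{\mathcal C}}
\def\PP{{\mathcal P}}
\def\E{{\mathcal E}}
\def\eps{\varepsilon}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\cof}{cof}
\DeclareMathOperator{\adj}{adj}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\area}{area}
\DeclareMathOperator{\id}{id}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}

\title[The nonlinear membrane energy]{The nonlinear membrane energy: variational derivation without growth condition from above}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Anza Hafsa and Mandallena derived the nonlinear membrane energy under the constraint $\det\nabla u>0$, for stored energies which are coercive of order $p$ and have growth of the same order away from $\det F=0$. We remove the growth condition. The membrane formula holds for every continuous frame-indifferent stored energy which is coercive of order $p\geq2$, under either of the constraints $\det\nabla u>0$ and $\det\nabla u=1$. The threshold $p=2$ is optimal.
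\end{abstract}

\maketitle

\section{Introduction}

Let a thin hyperelastic body have the reference configuration
$$
\Sigma_\eps:=\Sigma\times\left]-\tfrac\eps2,\tfrac\eps2\right[,
$$
where $\Sigma\subset\RR^2$ is a bounded Lipschitz domain. Its stored-energy function $W:\MM^{3\times3}\to[0,+\infty]$ is assumed to be coercive of some order $p>1$:
\begin{equation}\label{coer}
W(F)\geq c|F|^p-C.
\end{equation}
(Throughout, $c$ and $C$ are positive constants which may change from line to line.) The material is either compressible,
\begin{equation}\label{comp}
\hbox{\em $W$ is continuous, and finite exactly on $\{\det F>0\}$,}
\end{equation}
or incompressible,
\begin{equation}\label{incomp}
\hbox{\em $W$ is finite and continuous on $\{\det F=1\}$, and $+\infty$ elsewhere.}
\end{equation}
We want to prove that the energies
$$
E_\eps(u):=\frac1\eps\int_{\Sigma_\eps}W(\nabla u)\,dx\,dx_3,\qquad u\in W^{1,p}(\Sigma_\eps;\RR^3),
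$$
converge variationally, as $\eps\to0$, to the membrane energy
$$
E_{\rm mem}(v):=\int_\Sigma\Q W_0(\nabla v)\,dx,\qquad v\in W^{1,p}(\Sigma;\RR^3).
$$
Here $W_0(\xi):=\inf_{\zeta\in\RR^3}W(\xi\mid\zeta)$ for $\xi\in\MM^{3\times2}$, and $\Q W_0$ is the quasiconvex envelope of $W_0$.

According to \cite{AHM}, this formula goes back to unpublished work of Percivale. Le Dret and Raoult \cite{LDR} established it for finite $W$ with $p$-growth. After the work of Ben Belgacem \cite{BB}, Anza Hafsa and Mandallena \cite{AHM} proved it under (\ref{coer}), (\ref{comp}) and the condition
\begin{equation}\label{growth}
W(F)\leq c_\delta(1+|F|^p)\quad\hbox{whenever }\det F\geq\delta>0.
\end{equation}
The incompressible case with $p$-growth is due to Trabelsi \cite{Tr} and to Conti and Dolzmann \cite{CD}. Later papers add fracture \cite{ARS,MR} or compute the limit on Young measures \cite{NPP}. To our knowledge, all these derivations bound $W$ from above by the power of $|F|$ which bounds it from below, apart from a singular term in $\det F$. This excludes standard materials. For instance, the Mooney--Rivlin energy $a|F|^2+b|\cof F|^2+h(\det F)$ is in general coercive of order $2$ only, and grows at least with order $4$. The exponential laws used for biological membranes are also excluded.

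In the present paper we show that, when $p\geq2$, {\em no bound from above is needed} if $W$ is frame-indifferent:
\begin{equation}\label{frame}
W(RF)=W(F)\quad\hbox{for all }R\in SO(3).
\end{equation}
We use only a weak consequence of (\ref{frame}), which also follows from (\ref{growth}). Thus, for $p\geq2$, our theorem contains that of \cite{AHM}. For every $p<2$ we show that the formula can fail.

Without (\ref{growth}), neither the lower semicontinuity of $E_{\rm mem}$ nor the density in energy of smooth maps is covered by the classical theory. We deduce both from a Lipschitz truncation which puts the gradient in an arbitrarily small dilation of a sublevel set of the energy density. Lipschitz truncation was brought to lower semicontinuity problems by Acerbi and Fusco \cite{AF}. M\"uller \cite{Mu}, sharpening a lemma of Zhang \cite{Zh}, obtained a version of this precision for convex sets. Our sets are not convex, and the point is to control the area element as well. We first truncate with an almost sharp Lipschitz constant and a bound on the total area. This uses the minimal discs of Lytchak and Wenger \cite{LW} and a variant of Gromov's tree approximation \cite{Gr}. We then spread the area by stretching the domain. Maps which stretch a small planar set were constructed by Fischer and Kneuss \cite{FK} from the covering theorem of Alberti, Cs\"ornyei and Preiss \cite{ACP}. We need a version adapted to an arbitrary norm, and obtain it by duality from a determinant inequality in the spirit of Serre \cite{Se}.

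The results are stated in Section 2, the main one being Theorem \ref{main}. Section 3 reduces it to a two-dimensional statement, Theorem \ref{twod}. Section 4 deduces the latter from the truncation theorem, Theorem \ref{trunc}, which is proved in Section 8 after the preparations of Sections 5--7. Appendix A contains two geometric lemmas.

\section{Results}

\subsection{Variational convergence}
As in \cite{AHM}, we use the convergence of Anzellotti, Baldo and Percivale \cite{ABP}. Set $\pi_\eps(u):=\frac1\eps\int_{-\eps/2}^{\eps/2}u(\cdot,x_3)\,dx_3$.

\begin{definition}\label{def}
The family $E_\eps$ $\Gamma(\pi)$-converges to $E_{\rm mem}$ if for each $v\in W^{1,p}(\Sigma;\RR^3)$:
\begin{itemize}
\item[(i)] $E_{\rm mem}(v)\leq\liminf E_\eps(u_\eps)$ whenever $\pi_\eps(u_\eps)\to v$ in $L^p$;
\item[(ii)] $E_{\rm mem}(v)\geq\limsup E_\eps(u_\eps)$ for some $u_\eps$ with $\pi_\eps(u_\eps)\to v$ in $L^p$.
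\end{itemize}
\end{definition}

Let $\E^+(v)$ be the infimum of $\limsup E_\eps(u_\eps)$ over all families with $\pi_\eps(u_\eps)\to v$ in $L^p$. By a diagonal argument, this infimum is attained and $\E^+$ is lower semicontinuous in $L^p$. So (ii) means that $\E^+\leq E_{\rm mem}$.

\subsection{The upper bound for smooth deformations}
For $\xi=(\xi_1\mid\xi_2)$ set $J(\xi):=|\xi_1\wedge\xi_2|$. We define $\Q W_0$ as the supremum of the finite quasiconvex functions below $W_0$. Set
$$
\Lambda(\xi):=\max\big\{W_0(\xi'):\xi'^T\xi'=\xi^T\xi+I\big\},\qquad W_1:=\min\{W_0,\Lambda\}.
$$

\begin{lemma}\label{W0}
Assume {\rm(\ref{coer})}, and {\rm(\ref{comp})} or {\rm(\ref{incomp})}. Then $W_0$ is continuous, and finite exactly on the matrices of rank two. The functions $\Lambda$ and $W_1$ are finite and continuous. Moreover $\Q W_0=\Q W_1$, and this function is finite, quasiconvex and at least $c|\xi|^p-C$.
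\end{lemma}

\begin{proof}
By coercivity, the infimum defining $W_0$ is attained and $W_0$ is lower semicontinuous. It is upper semicontinuous because $\zeta$ can be kept fixed under (\ref{comp}), and rescaled under (\ref{incomp}). The assertions on $\Lambda$ and $W_1$ follow.

If $\nu$ is a unit vector normal to the range of $\xi$, then $\xi$ is the midpoint of the rank-one connected matrices $\xi'=\xi\pm\nu\otimes e_1$, for which $\xi'^T\xi'=\xi^T\xi+e_1\otimes e_1$. Repeating this with $e_2$ shows that every finite quasiconvex function below $W_0$ is below $\Lambda$. Hence $\Q W_0=\Q W_1$. The rest is standard for finite continuous integrands \cite{Da}.
\end{proof}

\begin{theorem}\label{smooth}
Assume {\rm(\ref{coer})}, and {\rm(\ref{comp})} or {\rm(\ref{incomp})}. Then $\E^+(v)\leq E_{\rm mem}(v)$ for all $v\in C^\infty(\RR^2;\RR^3)$.
\end{theorem}

\subsection{Lower semicontinuity and density}

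\begin{theorem}\label{twod}
Let $g:\MM^{3\times2}\to[0,+\infty[$ be quasiconvex, with $g(\xi)\geq c|\xi|^2-C$ and
\begin{equation}\label{H}
g(R\xi)\leq C(1+g(\xi))\quad\hbox{for all }R\in SO(3)\hbox{ and all }\xi.
\end{equation}
\begin{itemize}
\item[(i)] If $v_k\rightharpoonup v$ in $W^{1,2}(\Sigma;\RR^3)$, then $\int_\Sigma g(\nabla v)\leq\liminf\int_\Sigma g(\nabla v_k)$.
\item[(ii)] If $v\in W^{1,2}(\Sigma;\RR^3)$ and $g(\nabla v)\in L^1(\Sigma)$, there are $v_k\in C^\infty(\RR^2;\RR^3)$ with $v_k\to v$ in $L^2(\Sigma;\RR^3)$ and $\int_\Sigma g(\nabla v_k)\to\int_\Sigma g(\nabla v)$.
\end{itemize}
\end{theorem}

Both assertions come from the following truncation theorem.

\begin{theorem}\label{trunc}
Let $G:\MM^{3\times2}\to[0,+\infty[$ be quasiconvex, with $G(\xi)\geq c|\xi|^2-C$ and $G(R\xi)=G(\xi)$ for $R\in SO(3)$. Let $t\in]0,1[$, let $\Omega\subset\RR^2$ be open and bounded, and let $\Omega'\Subset\Omega$ be a smooth domain. There exist a constant $C$, levels $\lambda_j\to+\infty$ and upper semicontinuous functions $N_j:\MM^{3\times2}\to[0,+\infty[$ such that:
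\begin{itemize}
\item[(a)] $\lambda_jN_j\leq C(1+G)$, and for each $\xi$ we have $N_j(\xi)=0$ for large $j$;
\item[(b)] for each $j$, $N_j(\xi)/G(\xi)\to0$ as $|\xi|\to+\infty$;
\item[(c)] if $v\in W^{1,2}(\Omega;\RR^3)$ and $m:=\int_\Omega N_j(\nabla v)\leq1/\lambda_j$, there is a Lipschitz map $w:\Omega'\to\RR^3$ with
$$
G(t\nabla w)\leq\lambda_j\ \hbox{ a.e.}\qquad\hbox{and}\qquad|\{w\neq v\}|\leq Cm.
$$
\end{itemize}
\end{theorem}

\subsection{$\Gamma(\pi)$-convergence of $E_\eps$ to $E_{\rm mem}$}

\begin{theorem}\label{main}
Assume {\rm(\ref{coer})} with $p\geq2$, and {\rm(\ref{comp})} or {\rm(\ref{incomp})}. If $W$ is frame-indifferent, or more generally if $g=\Q W_0$ satisfies {\rm(\ref{H})}, then $E_\eps$ $\Gamma(\pi)$-converges to $E_{\rm mem}$ as $\eps\to0$.
\end{theorem}

Under (\ref{frame}) we have $\Q W_0(R\xi)=\Q W_0(\xi)$. Under (\ref{comp}) and (\ref{growth}) we have $\Q W_0\leq\Lambda\leq C(1+|\xi|^p)$. So (\ref{H}) holds in both cases.

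\begin{remark}
Let $h:\RR\to[0,+\infty]$ be any continuous function which is finite exactly on $]0,+\infty[$. Theorem \ref{main} applies to the Ogden energies
$$
\sum_ia_i\tr(F^TF)^{\alpha_i/2}+\sum_jb_j\tr(\cof F^TF)^{\beta_j/2}+h(\det F)
$$
with $a_i>0$, $b_j\geq0$ and $\max_i\alpha_i\geq2$. It applies to $e^{|F|^2}+h(\det F)$, and to fibre-reinforced energies such as $|F|^2+e^{(|Fe_1|^2-1)^2}+h(\det F)$. It also applies to the incompressible versions of all of these.
\end{remark}

The range of $p$ cannot be enlarged.

\begin{proposition}\label{sharp}
Let $1<p<2$. Set $W(F):=|F|^p+|\cof F|+1/\det F$ if $\det F>0$, and $W(F):=+\infty$ otherwise. Then {\rm(\ref{coer})}, {\rm(\ref{comp})} and {\rm(\ref{frame})} hold, but $E_\eps$ does not $\Gamma(\pi)$-converge to $E_{\rm mem}$.
\end{proposition}

We do not identify the limit in such cases. Nor do we know whether (\ref{H}) can be dropped for energies which are not frame-indifferent.

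\section{The passage 3D-2D}

Fix a closed disc $D$ containing $\overline\Sigma$. The first lemma is a corrugation in the manner of Nash and Kuiper \cite{Na,Ku}.

\begin{lemma}\label{corr}
Let $v:D\to\RR^3$ and $\chi:D\to]0,+\infty[$ be smooth. There are smooth maps $v_n$ with $v_n\to v$ and $\nabla v_n^T\nabla v_n\to\nabla v^T\nabla v+\chi I$ uniformly on $D$.
\end{lemma}

\begin{proof}
It suffices to add $\chi\,e_1\otimes e_1$ to the metric, and then to exchange the variables. The set $\partial_2v(D)$ is negligible in $\RR^3$. So, after adding $x_2a$ to $v$ for an arbitrarily small vector $a$, we may assume that $\partial_2v$ does not vanish. Identify $(\partial_2v)^\perp$ with $\mathbb C$ by a smooth orthonormal frame, and let $z(x)$ be the component of $\partial_1v$ in this plane. Set
$$
r:=\sqrt{|z|^2+\chi},\qquad\gamma(x,s):=r\,\frac{re^{is}+z}{r+\bar ze^{is}}.
$$
Then $|\gamma|=r$, and $\gamma(x,\cdot)$ has mean $z(x)$ by the mean value property. Hence $v_n:=v+\frac1n\int_0^{nx_1}(\gamma(x,s)-z(x))\,ds$ satisfies $v_n=v+O(1/n)$ and
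$$
\partial_1v_n=\partial_1v-z+\gamma(x,nx_1)+O(1/n),\qquad\partial_2v_n=\partial_2v+O(1/n).
$$
This gives the required metric.
\end{proof}

\begin{lemma}\label{lift}
If $v$ is a smooth immersion of $D$, then $\E^+(v)\leq\int_\Sigma W_0(\nabla v)$.
\end{lemma}

\begin{proof}
Let $\eta>0$. At a given point choose a minimizing $\zeta$. Correcting it along the normal, extend it to a smooth field $b^i$ on $D$ for which $\det(\nabla v\mid b^i)$ is constant. Near the point, $W(\nabla v\mid b^i)\leq W_0(\nabla v)+\eta$. Cover $D$ by finitely many such neighbourhoods. Glue the $b^i$ by a partition of unity whose members take only the values $0$ and $1$ outside a set of small measure. All convex combinations of the $(\nabla v\mid b^i)$ lie in one compact subset of $\{W<+\infty\}$. We thus obtain a smooth $b$ with $W(\nabla v\mid b)$ finite on $D$ and
$$
\int_\Sigma W(\nabla v\mid b)\leq\int_\Sigma W_0(\nabla v)+C\eta.
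$$

Set $u:=v+\theta b$, with $\theta:=x_3$ under (\ref{comp}). Under (\ref{incomp}), following \cite{CD}, let $\theta$ solve $\partial_3\theta=1/\det(\nabla v+\theta\nabla b\mid b)$ with $\theta(x,0)=0$, so that $\det\nabla u=1$. In both cases $\nabla u\to(\nabla v\mid b)$ uniformly as $x_3\to0$. Hence $\pi_\eps(u)\to v$ and $E_\eps(u)\to\int_\Sigma W(\nabla v\mid b)$.
\end{proof}

\subsection{Proof of Theorem \ref{smooth}}
We first show that
\begin{equation}\label{W1}
\E^+(v)\leq\int_\Sigma W_1(\nabla v).
\end{equation}
The set $A:=\{x\in D:W_0(\nabla v)\leq\Lambda(\nabla v)\}$ is compact, and $\nabla v$ has rank two near it. Apply Lemma \ref{corr} with $\eta\leq\chi\leq1$, $\chi=\eta$ on $A$, and $\chi=1$ outside a small neighbourhood $A'$ of $A$. For large $n$, $\nabla v_n$ stays in a compact set of matrices of rank two which is independent of $\eta$ and $A'$. Outside $A'$ we have $\limsup W_0(\nabla v_n)\leq\Lambda(\nabla v)=W_1(\nabla v)$. Since $\nabla v_n\rightharpoonup\nabla v$ and $|\nabla v_n|^2\to|\nabla v|^2+2\eta$ on $A$, we have $\int_A|\nabla v_n-\nabla v|^2\to2\eta|A|$. Therefore
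$$
\limsup_n\int_\Sigma W_0(\nabla v_n)\leq\int_\Sigma W_1(\nabla v)+o(1)\quad\hbox{as $\eta\to0$ and $|A'\setminus A|\to0$}.
$$
Lemma \ref{lift} and the lower semicontinuity of $\E^+$ give (\ref{W1}).

By mollification and bounded convergence, (\ref{W1}) extends to Lipschitz maps. Now $\Q W_1(\xi)$ is the infimum of $\int_YW_1(\xi+\nabla\phi)$ over $\phi\in W^{1,\infty}_0(Y;\RR^3)$, where $Y$ is the unit square \cite{Da}. Inserting rescaled copies of almost optimal $\phi$, we get $\E^+(v)\leq\int_\Sigma\Q W_1(\nabla v)$ for piecewise affine $v$. Smooth maps are $W^{1,\infty}$ limits of such maps, and $\Q W_1=\Q W_0$ is continuous.\hfill$\square$

\subsection{Proof of Theorem \ref{main}}
We apply Theorem \ref{twod} to $g=\Q W_0$.

Let $\pi_\eps(u_\eps)\to v$ in $L^p$ along a sequence of bounded energy, and set $\hat u_\eps(x,x_3):=u_\eps(x,\eps x_3)$. By coercivity $\|\partial_3\hat u_\eps\|_{L^p}\leq C\eps$. So, along a subsequence, $\hat u_\eps(\cdot,x_3)\to v$ in $L^p$ for a.e.\ $x_3$. Moreover
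$$
E_\eps(u_\eps)\geq\int_{-1/2}^{1/2}\int_\Sigma g(\nabla_x\hat u_\eps)\,dx\,dx_3.
$$
Fatou's lemma, the coercivity of $g$ and Theorem \ref{twod}(i) give Definition \ref{def}(i).

If $E_{\rm mem}(v)<+\infty$, the maps $v_k$ of Theorem \ref{twod}(ii) are bounded in $W^{1,p}$, and so converge in $L^p$. By Theorem \ref{smooth}, $\E^+(v)\leq\liminf\E^+(v_k)\leq E_{\rm mem}(v)$.\hfill$\square$

\subsection{Proof of Proposition \ref{sharp}}
We use cavitation, as in Ball and Murat \cite{BM}. Let $v(x):=(sx,0)$ with $s>1$. Since $W_0\geq J$ and $J$ is polyconvex, $E_{\rm mem}(v)\geq s^2|\Sigma|$.

On the unit disc, $y(x):=\sqrt{|x|^2+s^2-1}\,x/|x|$ satisfies $\det\nabla y=1$ and $|\nabla y|\leq2s/|x|$. It belongs to $W^{1,p}$ and equals $sx$ on the boundary. Fill $\Sigma$, up to a null set, with disjoint discs of radii less than $\eps$, and put a rescaled copy of $y$ in each. This gives $y_\eps$ converging uniformly to $sx$. For $u_\eps:=(y_\eps(x),x_3)$ we have $\pi_\eps(u_\eps)\to v$ and $|\cof\nabla u_\eps|=|\nabla u_\eps|$. Hence $E_\eps(u_\eps)\leq Cs^p|\Sigma|$, with $C$ independent of $s$. So Definition \ref{def}(i) fails for large $s$.\hfill$\square$

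\section{Lower semicontinuity and density in energy}

Here we deduce Theorem \ref{twod} from Theorem \ref{trunc}, applied to
$$
G(\xi):=\max_{R\in SO(3)}g(R\xi).
$$
This function is quasiconvex and frame-indifferent, and $g\leq G\leq C(1+g)$. Write $\xi\preceq\xi'$ if $\xi^T\xi\leq\xi'^T\xi'$. The next observation is classical in tension-field theory (see Pipkin \cite{Pi}).

\begin{lemma}\label{mono}
If $G$ is as in Theorem {\rm\ref{trunc}} and $\xi\preceq\xi'$, then $G(\xi)\leq G(\xi')$.
\end{lemma}

\begin{proof}
$G(\xi)$ depends only on $\xi^T\xi$. It is therefore even in each row, and it is convex in each row. So it does not increase when a row is multiplied by a number in $[0,1]$. Now $\xi=S\xi'$ for a contraction $S$ of $\RR^3$, and we use the singular value decomposition of $S$.
\end{proof}

\subsection{Proof of (i)}
Passing to a subsequence, assume that $\int_\Sigma g(\nabla v_k)$ has a finite limit $\ell$ and that $\nabla v_k$ generates a Young measure $(\nu_x)$. Then $\iint g\,d\nu_x\,dx\leq\ell$, and so $\iint G\,d\nu_x\,dx<+\infty$. Fix $t<1$ and a smooth domain $\Omega'\Subset\Sigma$, and apply Theorem \ref{trunc} with $\Omega=\Sigma$.

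Set $m_j:=\iint N_j\,d\nu_x\,dx$. By (a) and dominated convergence, $\lambda_jm_j\to0$. By (b), the sequence $N_j(\nabla v_k)$ is equi-integrable for fixed $j$. As $N_j$ is upper semicontinuous, $\limsup_k\int_\Sigma N_j(\nabla v_k)\leq m_j$.

Fix a large $j$, and let $w_k$ be the truncation of $v_k$ given by (c). Since $|\nabla w_k|\leq C\sqrt{\lambda_j}$, a subsequence of $\nabla w_k$ converges weakly$^*$ to some $\nabla w^j$. A finite quasiconvex integrand is weakly$^*$ lower semicontinuous on $W^{1,\infty}$ by Morrey's theorem \cite{Da}. Hence
\begin{align*}
\int_{\Omega'}g(t\nabla w^j)&\leq\lim_k\int_\Sigma\min\{g(t\nabla v_k),\lambda_j\}+C\lambda_jm_j\\
&\leq\iint g(t\xi)\,d\nu_x(\xi)\,dx+C\lambda_jm_j.
\end{align*}
Moreover
$$
\int_{\Omega'}|\nabla w^j-\nabla v|\leq\liminf_k\int_{\{w_k\neq v_k\}}|\nabla w_k-\nabla v_k|\leq C\big(\sqrt{\lambda_j}\,m_j+\sqrt{m_j}\big)\to0.
$$
By Fatou's lemma, $\int_{\Omega'}g(t\nabla v)\leq\iint g(t\xi)\,d\nu_x\,dx$. Since $g(t\xi)\leq G(\xi)$, we may let $t\to1$. Exhausting $\Sigma$ gives $\int_\Sigma g(\nabla v)\leq\ell$.\hfill$\square$

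\subsection{Proof of (ii)}
Call $v$ {\em approximable} if it satisfies the conclusion of (ii). This property passes to limits in $L^2$ along which the energies converge. We use two simple facts.

\smallskip
(F1) {\em Let $G(\nabla v)\in L^1$ and $v_n\to v$ in $L^2$. Suppose that $\nabla v_n\preceq\nabla v$ outside sets $A_n$ with $\int_{A_n}(1+G(\nabla v_n))\to0$. Then $g(\nabla v_n)\to g(\nabla v)$ in $L^1$.}

Indeed, $\limsup\|\nabla v_n\|_{L^2}\leq\|\nabla v\|_{L^2}$, so the gradients converge strongly. The functions $g(\nabla v_n)$ are equi-integrable by Lemma \ref{mono}.

\smallskip
(F2) {\em Given countably many closed balls of $\RR^3$ whose radii have sum at most $\eta$, there is a $1$-Lipschitz map $\Pi:\RR^3\to\RR^3$ with $|\Pi-\id|\leq\eta$ which is constant on each ball.}

For one ball with centre $y$, take $z\mapsto y+z-{\rm pr}(z)$, where pr is the nearest-point projection onto the ball. In general, compose such maps, noting that a $1$-Lipschitz map sends a ball into a ball of the same radius. Observe that $\nabla(\Pi\circ v)\preceq\nabla v$ a.e.

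\smallskip
Suppose that $v$ has finite energy on $\Omega$. By (a), the truncations $w_j$ of $v$ on $\Omega'$ exist for large $j$ and satisfy $\lambda_j|\{w_j\neq v\}|\to0$. Therefore
\begin{equation}\label{wj}
\int_{\{w_j\neq v\}}\big(1+G(t\nabla w_j)+|\nabla w_j|^2+|\nabla v|^2\big)\to0,
\end{equation}
and $w_j\to v$ in $W^{1,2}(\Omega')$ by Poincar\'e's inequality.

\smallskip
{\em Step 1. If $v$ extends with finite energy to a neighbourhood of $\overline\Sigma$, then $v$ is approximable.} Take $\Omega'\supset\overline\Sigma$. The Lipschitz maps $tw_j$ are approximable by mollification. By (\ref{wj}) and (F1), so is $tv$. Let $t\to1$.

\smallskip
The remaining steps reduce the general case to this one. Cut $\partial\Sigma$ by a finite set $X$ into closed arcs $\Gamma_i$, each contained in one Lipschitz chart. There are vectors $d_i$ such that $x+hd_i\in\Sigma$ for $x\in\overline\Sigma$ near $\Gamma_i$ and small $h>0$.

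\smallskip
{\em Step 2. We may assume that $v$ is constant near each point of $X$.} Extend $v$ to $W^{1,2}(\RR^2;\RR^3)$. Around each point of $X$ there are arbitrarily small circles on which $v$ has arbitrarily small oscillation. By (F2), choose $\Pi$ close to the identity such that $\Pi\circ v$ is constant on these circles. Replace $v$ by $\Pi\circ v$ outside the circles and by the corresponding constants inside. By (F1), these maps converge to $v$ in energy on $\Sigma$.

So $v$ extends with finite energy to $\Omega:=\Sigma\cup B(X,\rho)$ for some $\rho>0$. Choose $b\in C_c^\infty(\RR^2;\RR^2)$ equal to $d_i$ near $\Gamma_i\setminus B(X,\rho/2)$ for each $i$. Then $K_0:=\overline\Sigma\cap{\rm supp}\,\nabla b$ is a compact subset of $\Omega$.

\smallskip
{\em Step 3. We may assume that $v$ has finite energy on $\Omega$ and is Lipschitz near $K_0$.} Take $K_0\subset\Omega'\Subset\Omega$ and $\varphi\in C_c^\infty(\Omega')$ equal to $1$ near $K_0$. Fix a compact interval of regular values of $\varphi$ in $]0,1[$. By (\ref{wj}) and the coarea formula, this interval contains values $s_j$ such that $v$ is absolutely continuous on $L_j:=\{\varphi=s_j\}$ and
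$$
\int_{L_j\cap\{w_j\neq v\}}(1+|\nabla v|+|\nabla w_j|)\,d\mathcal H^1\to0.
$$
For large $j$, the set $L_j\cap\{w_j\neq v\}$ is a countable union of open arcs, and $w_j=v$ at their ends. The two images of such an arc lie in one ball, whose radius is the sum of their lengths. By (F2) there are $1$-Lipschitz maps $\Pi_j\to\id$ with $\Pi_j\circ w_j=\Pi_j\circ v$ on $L_j$.

Define $v_j:=\Pi_j\circ w_j$ on $\{\varphi>s_j\}$ and $v_j:=\Pi_j\circ v$ on the rest of $\Omega$. Then $v_j\in W^{1,2}(\Omega;\RR^3)$ is Lipschitz near $K_0$. By (\ref{wj}) and (F1), $tv_j\to tv$ in energy on $\Omega$. It thus suffices to treat the maps $tv_j$, and then to let $t\to1$.

\smallskip
{\em Step 4.} For small $h>0$, the diffeomorphism $\Phi_h:=\id+hb$ maps $\overline\Sigma$ into $\Omega$. Outside ${\rm supp}\,\nabla b$ we have $\nabla(v\circ\Phi_h)=\nabla v\circ\Phi_h$. Near $K_0$ these gradients are uniformly bounded. Hence $v\circ\Phi_h$ has finite energy near $\overline\Sigma$, and converges to $v$ in $L^2$ and in energy on $\Sigma$ as $h\to0$. Step 1 concludes the proof.\hfill$\square$

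\section{The sublevel sets of $G$}

Let $G$ be as in Theorem \ref{trunc}, let $\lambda>G(0)$, and set $K:=\{G\leq\lambda\}$. This is a compact neighbourhood of $0$. It contains every rank-one segment whose ends it contains, and it contains $\xi$ whenever $\xi\preceq\xi'\in K$. Set
$$
\|x\|:=\max_{\xi\in K}|\xi x|\quad(x\in\RR^2),\qquad\kappa:=\max_{\xi\in K}J(\xi).
$$
We write $\|\cdot\|_*$ for the dual norm. For matrices, $\|\cdot\|$ is the operator norm, $\RR^3$ being Euclidean. Thus $\|\xi\|\leq1$ on $K$. We denote by $(z;y)$ the matrix with rows $z$, $y$ and $0$. Since only $\xi^T\xi$ matters, every $\xi$ may be taken of this form, and the two rows may be rotated.

Call a norm {\em normalized} if $\max\{|x_1|,|x_2|\}\leq\|x\|\leq|x_1|+|x_2|$. By Auerbach's lemma, this can be achieved by a linear change of variables. In Sections 5--7 the norm is normalized, and no constant depends on it.

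Let $\PP$ be the set of projections $P=\tau\otimes\tau^*$ with $\|\tau\|=\|\tau^*\|_*=\tau^*\cdot\tau=1$. It contains the coordinate projections $P_1$ and $P_2$. In particular, a diagonal matrix with entries in $[0,a]$ has norm at most $a$. Let $\CC$ be the convex cone generated by $\{I-P:P\in\PP\}$. It contains $I$.

Call $S\in\MM^{2\times2}$ {\em accretive} if $\tr(PS)=\tau^*\cdot S\tau\geq0$ for all $P\in\PP$. Every element of $\CC$ is accretive. If $S$ is accretive, then $\|(I+sS)x\|\geq\|x\|$ for $s\geq0$, and so
\begin{equation}\label{accr}
\|(I+S)^{-1}\|\leq1,\qquad\det S\geq0,\qquad\tr S=\tr(P_1S)+\tr(P_2S)\geq0.
\end{equation}

\begin{lemma}\label{K}
\begin{itemize}
\item[(i)] If $\xi$ has rank at most one and $\|\xi\|\leq1$, then $\xi\in K$.
\item[(ii)] If $0<\delta<1$, $\|\xi\|\leq1-\delta$ and $J(\xi)\leq\delta\kappa/8$, then $\xi\in K$.
\item[(iii)] If $\xi\in K$ and $B\in\CC$, then $\xi(I+B)^{-1}\in K$.
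\item[(iv)] For each $t\in]0,1[$ there is $\delta(t)>0$, depending only on $t$, such that $t\xi F\in K$ whenever $\xi\in K$ and $\|F-I\|\leq\delta(t)$.
\end{itemize}
\end{lemma}

\begin{proof}
(i) The set $\{z:(z;0)\in K\}$ is compact and convex. It contains $\xi^Ta$ for all $\xi\in K$ and all unit vectors $a$. Its support function is therefore $\|\cdot\|$, so it is the dual unit ball.

(ii) Take $\xi'\in K$ with $J(\xi')=\kappa$. By simultaneous diagonalization, we may assume that $\xi'=(\alpha;\beta)$ and $\xi=(a\alpha;b\beta)$ with $a\geq b\geq0$. Then $ab\leq\delta/8$. If $a\leq1$, then $\xi\preceq\xi'$. Otherwise $b\leq\delta/8$. Rotate the rows of $\xi$ by the angle $\phi\in]0,\pi/2[$ with $\sin\phi=1/(2a)$. They become
$$
y=\tfrac12\alpha+b\cos\phi\,\beta,\qquad z=\cot\phi\,y-2ab\,\beta.
$$
With $s:=\delta/2$, write $z=(1-s)z_1+sz_0$, where $z_1:=\cot\phi\,y/(1-s)$ and $z_0:=-(2ab/s)\beta$. The quadratic form of $(z_0;y)$ is at most $\frac12\alpha^2+(2b^2+\frac14)\beta^2$. Hence $(z_0;y)\preceq\xi'$. The matrix $(z_1;y)$ has rank one, and its norm is at most
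$$
\frac{\|y\|_*}{(1-s)\sin\phi}=\frac{\|a\alpha+b\cot\phi\,\beta\|_*}{1-s}\leq\frac{1-\delta+\delta/4}{1-\delta/2}\leq1.
$$
So $(z;y)$ lies on a rank-one segment with ends in $K$.

(iii) We use induction on the number of generators in $B$. Let $F\in I+\CC$ with $\xi F^{-1}\in K$, and let $F_s:=F+s(I-P)$ with $s>0$. Since $\adj(I-P)=P$,
$$
F_s^{-1}=\frac{(\det F)F^{-1}+s\beta\,(P/\beta)}{\det F+s\beta},\qquad\hbox{where }\beta:=\tr(PF)\geq1.
$$
Also $F_s^{-1}-F^{-1}$ has rank one. So $\xi F_s^{-1}$ lies on a rank-one segment from $\xi F^{-1}$ to $\xi P/\beta$, and the latter is in $K$ by (i).

(iv) Let $s\in]0,1[$, and let $S=h\otimes n$ with $n\cdot h=0$ and $\|S\|\leq(1-s)\sqrt{1-s^2}$. We claim that $s^2\xi(I+S)\in K$. Rotate the rows so that $\xi=(z;y)$ with $y\cdot h=0$. Then $\xi(I+S)=(z+(z\cdot h)n;y)$, and $y$ is parallel to $n$. The row $z':=s^2(z\cdot h)n/(1-s)$ has norm at most $\sqrt{1-s^2}$, so $(z';sy)\in K$ by (i). Combining this with $(sz;sy)\in K$ gives $(s^2z+(1-s)z';sy)\in K$. Multiplying the second row by $s$ proves the claim.

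Fix three linearly independent nilpotent matrices. By the inverse function theorem, every $F$ near $I$ equals $\mu(I+S_1)(I+S_2)(I+S_3)$, where $\mu$ is near $1$ and the $S_i$ are small multiples of these matrices. Choose $s$ with $s^6>t$ and apply the claim three times.
\end{proof}

\section{Truncation with control of the area}

For a Lipschitz map $H$ of a planar set, put $\area(H):=\int J(\nabla H)$. For an open set $\Omega$, put $\Omega_r:=\{x\in\Omega:\dist(x,\partial\Omega)>r\}$.

We recall the Whitney decomposition in the form we need. Let $f\geq0$ be a bounded Borel function with bounded support, and let $\theta\in]0,1[$. Let $U$ be the union of the open axis-parallel squares on which the mean of $f$ exceeds $\theta$. The maximal closed dyadic squares $Q$ with $5Q\subset U$ form a locally finite tiling of $U$. The sides $\ell(Q)$ of touching squares differ by a factor of at most $2$, the squares $3Q$ have bounded overlap, and
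\begin{equation}\label{whit}
|U|\leq\frac C\theta\int f,\qquad\int_{3Q}f\leq C\theta|Q|.
\end{equation}

\begin{proposition}\label{A}
For each $\delta>0$ there is $C(\delta)$ with the following property. Let $\kappa>0$, let $v\in C^\infty(\RR^2;\RR^3)$, and let $Z\subset\Omega$ be bounded open sets such that $\|\nabla v\|\leq1$ and $J(\nabla v)\leq\kappa$ in $\Omega\setminus Z$. Set
$$
f:=\big(1+\|\nabla v\|+J(\nabla v)/\kappa\big)1_Z,\qquad m:=\int f,\qquad r:=C(\delta)\sqrt m.
$$
Then there are an open set $U\supset Z$ and a locally Lipschitz map $w:\Omega_r\to\RR^3$, equal to $v$ outside $U$, such that
$$
|U|\leq C(\delta)m,\qquad\|\nabla w\|\leq1+\delta\ \hbox{ a.e.},\qquad\int_{U\cap\Omega_r}J(\nabla w)\leq C(\delta)\kappa m.
$$
\end{proposition}

\begin{proof}
It suffices to take $\delta$ small and to obtain the bound $1+O(\delta)$, with an absolute implied constant. Fix an integer $n\geq\delta^{-2}$. We shall then choose $\sigma$, $\theta$ and $\kappa_0$ small, in this order and depending only on $\delta$.

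Take the set $U$ and the Whitney squares associated with $f$ and $\theta$. Then $Z\subset U$. Since $\ell(Q)\leq|U|^{1/2}$, every square meeting $\Omega_r$ satisfies $3Q\subset\Omega$. We define $w$ on these squares. In $\Omega$ we have $\|\nabla v\|\leq1+f$ and $J(\nabla v)\leq\kappa(1+f)$.

\smallskip
{\em Step 1. The skeleton.} An {\em edge} is a nondegenerate segment of the form $Q\cap Q'$. Each side of a square consists of one or two edges. Divide each edge into $n$ equal parts, and call the division points, ends included, {\em nodes}. A square has at most $8n$ nodes, at mutual distances at least $\ell(Q)/(2n)$.

By averaging and (\ref{whit}), choose for each node $x$ a point $\hat x$ such that, for each of the at most four squares $Q\ni x$,
\begin{equation}\label{riesz}
|\hat x-x|\leq\sigma\ell(Q),\qquad\int_{3Q}\frac{f(y)}{|y-\hat x|}\,dy\leq\frac{C\theta}\sigma\ell(Q).
\end{equation}
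Let $x\neq y$ be nodes of $Q$. Consider the broken lines $[\hat x,z]\cup[z,\hat y]$ with $z\in B(\frac{x+y}2,\sigma\ell(Q))$. By polar coordinates and (\ref{riesz}), the integral of $f$ along them is on average at most $C(\sigma)\theta\ell(Q)$. Fix one, denoted $c_{xy}$, which satisfies this bound. For consecutive nodes on an edge we make this choice once, using the smaller square. If $\sigma$ and then $\theta$ are small,
\begin{equation}\label{len}
{\rm length}(v\circ c_{xy})\leq(1+\delta)\|x-y\|.
\end{equation}

Up to similarity there are finitely many configurations of nodes. Hence, for small $\sigma$, the lines $c_{xy}$ joining consecutive nodes of $Q$ form a Jordan polygon, which bounds a closed disc $D_Q\subset3Q$. Moreover $c_{xy}\subset D_Q$ whenever $x$ and $y$ are not on a common side of $Q$. Let $d$ be the infimum of the lengths of the images under $v$ of polygonal paths in $D_Q$ joining two points. Following the polygon for nodes on a common side, we get
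\begin{equation}\label{dist}
d(\hat x,\hat y)\leq(1+\delta)\|x-y\|\quad\hbox{for all nodes $x,y$ of $Q$.}
\end{equation}

Define $\gamma$ on the edges as follows: between consecutive nodes $x$ and $y$, it is the constant-speed parametrization of $v\circ c_{xy}$. By (\ref{len}), its speed is at most $1+\delta$.

\smallskip
{\em Step 2. An inner map and a homotopy.} Rescale domain and target by the same factor, so that $Q=[0,1]^2$. We construct Lipschitz maps $\bar w:Q\to\RR^3$ and $H:\partial Q\times[0,1]\to\RR^3$, with $H(\cdot,0)=\gamma$ and $H(\cdot,1)=\bar w|_{\partial Q}$, such that
\begin{equation}\label{H1}
\|\nabla\bar w\|\leq1+2\delta,\quad|\partial_sH|\leq1+3\delta,\quad|\partial_tH|\leq\frac Cn,\quad\area(H)\leq C(\delta)\kappa.
\end{equation}
Here $s$ is arclength on $\partial Q$ and $t\in[0,1]$.

Suppose first that $\kappa\geq\kappa_0$. Let $\bar w(x)$ be the mean of $v$ on $B(x,1/n)$. Then $\|\nabla\bar w\|\leq1+Cn^2\theta\leq1+\delta$. At a node $x$, (\ref{riesz}) gives
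$$
|\bar w(x)-v(\hat x)|\leq C\int_{B(x,1/n)}\frac{1+f(y)}{|y-\hat x|}\,dy\leq\frac Cn.
$$
So $|\bar w-\gamma|\leq C/n$ on $\partial Q$. Let $H$ be the linear interpolation between $\gamma$ and $\bar w$. Its area is at most $C\leq C\kappa/\kappa_0$.

Suppose now that $\kappa<\kappa_0$. We have $a:=\int_{D_Q}J(\nabla v)\leq C\kappa$. By Lemma \ref{tree} and (\ref{dist}), there is a polygonal tree $T\subset D_Q$, meeting $\partial D_Q$ exactly at the points $\hat x$, such that
$$
d_T(\hat x,\hat y)\leq(1+\delta)\|x-y\|+Cn\sqrt\kappa\leq(1+2\delta)\|x-y\|,
$$
provided $\kappa_0$ is small. Identifying points at $d_T$-distance zero gives a finite metric tree $\overline T$, on which $v$ induces a $1$-Lipschitz map $\bar v$. Finite metric trees are hyperconvex, so Lipschitz maps into them extend from any subset of any metric space with the same constant \cite{AP}. Extend $x\mapsto\hat x$ to a $(1+2\delta)$-Lipschitz map $(Q,\|\cdot\|)\to\overline T$, and let $\bar w$ be its composition with $\bar v$. The image of $\bar w$ has zero area.

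Let $x$ and $y$ be consecutive nodes. The line $c_{xy}$ and the arc of $T$ from $\hat x$ to $\hat y$ form a Jordan polygon in $D_Q$. So their images under $v$ are joined by a Lipschitz homotopy with fixed ends and area at most $a$. Changes of parametrization, and geodesic homotopies in $\overline T$, add no area. Hence $\gamma|_{[x,y]}$ and $\bar w|_{[x,y]}$ are also joined by such a homotopy. Lemma \ref{homot}, with $\eta=\min\{\delta,\kappa\}$, now defines $H$ on $[x,y]\times[0,1]$. Summing over at most $8n$ segments gives (\ref{H1}).

\smallskip
{\em Step 3. Assembly.} Let $h:[0,1]\to[0,1]$ be continuous, equal to $0$ on $[0,\delta]$ and to $1$ on $[1-\delta,1]$, and affine in between. Reparametrize each edge by a rescaled copy of $h$. On the bottom, top, left and right sides of $Q$ this gives nondecreasing maps $h_b,h_t,h_l,h_r$ of $[0,1]$. They have slope at most $1+O(\delta)$, differ from the identity by at most $\delta$, and are constant on $[0,\delta/2]$ and on $[1-\delta/2,1]$. Define $\chi:Q\to Q$ by
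\begin{align*}
\chi_1(x)&:=(1-h(x_2))h_b(x_1)+h(x_2)h_t(x_1),\\
\chi_2(x)&:=(1-h(x_1))h_l(x_2)+h(x_1)h_r(x_2).
\end{align*}
The diagonal entries of $\nabla\chi$ lie in $[0,1+O(\delta)]$ and the others are $O(\delta)$. Thus $\|\nabla\chi\|\leq1+O(\delta)$. The frame $\{\dist(x,\partial Q)\leq\delta/2\}$ is mapped into $\partial Q$. Set
$$
w(x):=\begin{cases}H\big(\chi(x),\frac2\delta\dist(x,\partial Q)\big)&\hbox{in the frame,}\\ \bar w(\chi(x))&\hbox{in the rest of }Q.\end{cases}
$$
Since $1/(n\delta)\leq\delta$, (\ref{H1}) gives $\|\nabla w\|\leq1+O(\delta)$.

In the four corner squares of the frame, $\chi$ is constant and $J(\nabla w)=0$. In the rest of the bottom strip, $w(x)=H((h_b(x_1),0),2x_2/\delta)$ with $h_b$ monotone, and similarly in the other strips. So the frame contributes at most $\area(H)$ to the area of $w$. The interior contributes $0$ if $\kappa<\kappa_0$, and at most $C$ otherwise. In the original scale,
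$$
\int_QJ(\nabla w)\leq C(\delta)\kappa|Q|.
$$

On an edge, $w$ is $\gamma$ reparametrized by $h$, whichever square is used. So $w$ is continuous across the edges. It equals $v(\hat x)$ at each corner $x$ of $Q$, and hence $|w-v|\leq C(v)\dist(\cdot,\RR^2\setminus U)$. Setting $w:=v$ outside $U$ therefore gives a locally Lipschitz map, with $\nabla w=\nabla v$ a.e.\ outside $U$. Summing the area bounds and using (\ref{whit}) completes the proof.
\end{proof}

\section{Stretching a small set}

\begin{proposition}\label{B}
For each $\delta>0$ there is $C(\delta)$ with the following property. For every $\omega\in C_c(\RR^2)$ with $\omega\geq0$, there is a smooth diffeomorphism $\Phi$ of $\RR^2$ such that:
\begin{itemize}
\item[(i)] $|\{\Phi\neq\id\}|\leq C(\delta)\|\omega\|_{L^2}^2$ and $|\Phi-\id|\leq C(\delta)\|\omega\|_{L^2}$;
\item[(ii)] at each point, $(\nabla\Phi)^{-1}=(I+B)^{-1}F$ with $B\in\CC$ and $\|F-I\|\leq\delta$;
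\item[(iii)] $\det\nabla\Phi\geq\omega^2/2$ wherever $\omega\geq1$.
\end{itemize}
\end{proposition}

For $s\geq0$ set
$$
\CC_s:=\{\mu I+B:\mu\geq0,\ B\in\CC,\ \mu\tr B\geq s^2\}\subset\CC.
$$
These sets are convex and decrease with $s$. We have $\CC_0=\CC$, $\CC_s+\CC_{s'}\subset\CC_{s+s'}$ and $sI\cdot2\in\CC_s$. In particular they depend continuously on $s$ in the Hausdorff distance. By (\ref{accr}),
\begin{equation}\label{detC}
\det(I+A)\geq s^2\quad\hbox{for }A\in\CC_s.
\end{equation}

We need a dual estimate. If $\sigma\in\MM^{2\times2}$ satisfies $\sigma:B\geq0$ for all $B\in\CC$, then
\begin{equation}\label{dual}
\det\sigma\geq0\qquad\hbox{and}\qquad\inf_{A\in\CC_s}\sigma:A\leq3s\sqrt{\det\sigma}.
\end{equation}
To see this, let $S:=\adj\sigma^T$. It has the same trace and determinant as $\sigma$, and $\tr(PS)=\sigma:(I-P)$. Let $\rho\geq0$ be the minimum of this quantity over $\PP$, attained at $P$. Then $S-\rho I$ is accretive. By (\ref{accr}), $\tr S\geq2\rho$ and
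$$
\det S=\det(S-\rho I)+\rho\tr S-\rho^2\geq\tfrac12\rho\tr S.
$$
Taking $A=\mu I+(s^2/\mu)(I-P)$ and optimizing in $\mu$ bounds the infimum by $2s\sqrt{\rho\tr S}$. This proves (\ref{dual}).

\begin{lemma}\label{per}
Let $\omega\geq0$ be continuous on $\mathbb T:=\RR^2/\mathbb Z^2$, with $\|\omega\|_{L^2}<\delta/6$. There is $b\in C^\infty(\mathbb T;\RR^2)$ such that $\dist(\nabla b(x),\CC_{\omega(x)})<\delta$ for all $x$. The oscillation of $b$ is at most $C\delta$.
\end{lemma}

\begin{proof}
The continuous matrix fields $F$ with $\dist(F(x),\CC_{\omega(x)})<\delta$ for all $x$ form a nonempty open convex set $\mathcal O$. Suppose that it contains no gradient of a smooth periodic map. By the Hahn--Banach theorem, there is a nonzero matrix-valued measure which annihilates these gradients and is nonnegative on $\mathcal O$.

Choose $\eta>0$ with $\|\omega+\eta\|_{L^2}<\delta/6$. Let $\sigma\neq0$ be a mollification of the measure, at a scale on which $\omega$ varies by less than $\eta$. Consider bounded measurable fields $F=A+e$ with $A(x)\in\CC_{\omega(x)+\eta}$ and $|e|\leq\delta/2$. By convexity their mollifications belong to $\mathcal O$, and so $\int\sigma:F\geq0$.

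Adding large elements of $\CC$ to $A$, we see that $\sigma(x):B\geq0$ for all $x$ and all $B\in\CC$. Choosing $A$ and $e$ almost optimally and using (\ref{dual}), we get
$$
\frac\delta2\int|\sigma|\leq3\int(\omega+\eta)\sqrt{\det\sigma}\leq3\|\omega+\eta\|_{L^2}\Big(\int\det\sigma\Big)^{1/2}.
$$
The rows of $\sigma$ are periodic and divergence-free. Hence $\int\det\sigma=\det\int\sigma\leq(\int|\sigma|)^2$, which is a contradiction. So $b$ exists.

Let $d:=b(x)-b(y)\neq0$. Choose $z\in x-y+\mathbb Z^2$ with $\|z+4d/\|d\|\,\|\leq1$, so that $3\leq\|z\|\leq5$. Let $z^*$ satisfy $\|z^*\|_*=1$ and $z^*\cdot z=\|z\|$. Then $z^*\cdot d\leq-\|d\|/2$. On the other hand, the elements of $\CC$ are accretive, and so $z^*\cdot d=\int_0^1z^*\cdot\nabla b(y+sz)z\,ds\geq-C\delta$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{B}]
Again it suffices to take $\delta$ small and to obtain $O(\delta)$ in (ii). Take the Whitney squares associated with $f=\omega^2$ and $\theta=c\delta^2$, where $c$ is a small absolute constant. Finitely many of them cover $\{\omega\geq1\}$.

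For each of these squares $Q$, let $\zeta$ be a cut-off function equal to $1$ on $Q$ and supported in $2Q$, with $|\nabla\zeta|\leq C/\ell(Q)$. By (\ref{whit}), Lemma \ref{per} applies after rescaling to $\zeta\omega$ on the torus made from $3Q$. Subtract a constant from the resulting field and multiply by $\zeta$. This gives a field $b_Q$, supported in $2Q$, with $|b_Q|\leq C\delta\ell(Q)$. Its gradient is within $O(\delta)$ of $\CC$ everywhere, and within $O(\delta)$ of $\CC_{\omega(x)}$ at each $x\in Q$.

Set $\Phi:=\id+\sum_Qb_Q$. By bounded overlap, $\nabla\Phi=I+B+e$ with $B\in\CC$ and $|e|=O(\delta)$. Where $\omega\geq1$, we may take $B\in\CC_{\omega(x)}$. Writing
$$
\nabla\Phi=\big(I+e(I+B)^{-1}\big)(I+B)
$$
and using (\ref{accr}) and (\ref{detC}), we obtain (ii), (iii) and $\det\nabla\Phi>0$. A local diffeomorphism of $\RR^2$ which is the identity outside a compact set is a diffeomorphism. Finally, (i) follows from (\ref{whit}) and $\ell(Q)\leq|U|^{1/2}$.
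\end{proof}

\section{Proof of the truncation theorem}

Let $\kappa(\lambda):=\max\{J(\xi):G(\xi)\leq\lambda\}$ and $q(\lambda):=\lambda/\kappa(\lambda)$. We distinguish two cases.

\subsection{The case $\liminf_{\lambda\to+\infty}q(\lambda)<+\infty$}
There are $\lambda_j\to+\infty$ and matrices $\xi_j$ with $G(\xi_j)\leq\lambda_j$ and $J(\xi_j)\geq c\lambda_j$. Since $|\xi_j|^2\leq C\lambda_j$, both singular values of $\xi_j$ are at least $c\sqrt{\lambda_j}$. By Lemma \ref{mono}, $G\leq\lambda_j$ on the ball of radius $c\sqrt{\lambda_j}$.

For each $s>0$, the classical truncation \cite[Proposition A.1]{FJM} gives a map $w$ on $\Omega'$ with
$$
|\nabla w|\leq Cs,\qquad|\{w\neq v\}|\leq\frac Cs\int_{\{|\nabla v|>s\}}|\nabla v|.
$$
Take $s=c'\sqrt{\lambda_j}$ with $c'$ small. Then (a), (b) and (c) hold with $N_j(\xi):=\lambda_j^{-1/2}|\xi|\,1_{\{|\xi|\geq s\}}$.

\subsection{The case $q(\lambda)\to+\infty$}
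Choose large levels $\lambda_j\to+\infty$, with $\lambda_j>2G(0)$, such that $q(\lambda_j)\leq2q(\lambda')$ for all $\lambda'\geq\lambda_j$. Fix $j$ and write $\lambda=\lambda_j$. With the notation of Section 5, set
$$
N_j(\xi):=\big(1+\|\xi\|+J(\xi)/\kappa\big)1_{\{G(\xi)\geq\lambda\}}.
$$

{\em Proof of (a) and (b).} We have $J(\xi)\leq G(\xi)/q(G(\xi))$. This and coercivity give (b). It also gives $\lambda J(\xi)/\kappa\leq2G(\xi)$ when $G(\xi)\geq\lambda$. If $s:=\|\xi\|>1$, there is a row $z$ with $(z;0)\preceq\xi$ and $\|z\|_*=s$. Since $G(z/s;0)\geq\lambda$, convexity in the row yields
$$
G(\xi)\geq G(0)+s(\lambda-G(0))\geq s\lambda/2.
$$
Hence $\lambda N_j\leq5G$, and (a) follows.

\smallskip
{\em Proof of (c).} Normalize the norm by a change of variables $x=Ly$. This preserves $N_j(\nabla v)$ and divides all measures by $|\det L|$. For large $\lambda$ we have $|x|\leq\|x\|\leq C\sqrt\lambda\,|x|$ in the original variables. So $|L|\leq C$, $|L^{-1}|\leq C\sqrt\lambda$ and $|L|^2/|\det L|\leq C\sqrt\lambda$. The margins in Propositions \ref{A} and \ref{B} are at most $C(m/|\det L|)^{1/2}$ in the new variables. In the original ones they are therefore at most
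$$
C(\sqrt\lambda\,m)^{1/2}\leq C\lambda^{-1/4}.
$$
Fix $\Omega'\Subset\Omega''\Subset\Omega$, and take the levels so large that these margins are much smaller than $\dist(\Omega',\partial\Omega'')$. From now on we use the new variables.

Take $v_n\in C^\infty(\RR^2;\RR^3)$ converging to $v$ in $W^{1,2}(\Omega'')$. Since $N_j$ is upper semicontinuous with at most quadratic growth, $m_n:=\int_{\Omega''}N_j(\nabla v_n)$ satisfies $\limsup m_n\leq m$. Choose $\delta\leq\delta(t)$ with $t(1+\delta)^2\leq(1+t)/2$, and set $M:=16/(1-t)$.

Apply Proposition \ref{A} to $v_n$ on $\Omega''$, with $Z:=\{x\in\Omega'':\nabla v_n(x)\notin K\}$. This gives a set $U$ and a map $\tilde w$ on $\Omega''_r$. By Lusin's theorem there is a nonnegative $\omega\in C_c(\RR^2)$ with $\int\omega^2\leq Cm_n$ and
$$
\omega^2\geq2M\big(1+J(\nabla\tilde w)/\kappa\big)\quad\hbox{on }(U\cap\Omega''_r)\setminus X,
$$
where the exceptional set $X$ has measure as small as we wish. Let $\Phi$ be given by Proposition \ref{B}, and set $w_n:=\tilde w\circ\Phi^{-1}$ on $\Omega'$. Then $|\{w_n\neq v_n\}|\leq Cm_n$, and
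$$
\nabla w_n(\Phi(x))=\nabla\tilde w(x)(I+B)^{-1}F,\qquad\|\nabla w_n\|\leq(1+\delta)^2.
$$

For a.e.\ $x\notin U$ we have $\nabla\tilde w(x)\in K$. So $t\nabla w_n(\Phi(x))\in K$ by Lemma \ref{K}(iii) and (iv). For $x\in U$, the same conclusion follows from Lemma \ref{K}(ii) provided that
$$
J\big(\nabla w_n(\Phi(x))\big)=\frac{J(\nabla\tilde w(x))}{\det\nabla\Phi(x)}\leq\frac\kappa M.
$$
This holds outside $X$, by Proposition \ref{B}(iii). As $J(\nabla\tilde w)\leq C$, it also holds at the points of $X$ where $\det\nabla\Phi\geq CM/\kappa$. The image under $\Phi$ of the remaining points has measure at most $CM|X|/\kappa$. We can therefore arrange that $|\{t\nabla w_n\notin K\}|\leq1/n$.

The maps $w_n$ are uniformly Lipschitz and agree with $v_n$ on most of $\Omega'$. Along a subsequence, $w_n\to w$ uniformly and $v_n\to v$ a.e. Hence $|\{w\neq v\}|\leq C\limsup m_n\leq Cm$. Finally, $\max\{G(t\,\cdot),\lambda\}$ is quasiconvex, so Morrey's theorem gives
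$$
\int_{\Omega'}\max\{G(t\nabla w),\lambda\}\leq\liminf_n\int_{\Omega'}\max\{G(t\nabla w_n),\lambda\}=\lambda|\Omega'|.
$$
Thus $G(t\nabla w)\leq\lambda$ a.e.\hfill$\square$

\appendix

\section{Two geometric lemmas}

\subsection{Homotopies of small area}
We use the following result of Lytchak and Wenger \cite[Theorem 1.2 and Section 6]{LW}, which builds on \cite{LW2}. We state it for Euclidean targets.

\begin{theorem}\label{LW}
Let $\Gamma\subset\RR^d$ be a rectifiable Jordan curve. Let $a$ be the least area of a $W^{1,2}$ disc whose trace is a weakly monotone parametrization of $\Gamma$. There exist a {\rm CAT(0)} space $Y$, homeomorphic to a closed disc and with $\mathcal H^2(Y)=a$, and a $1$-Lipschitz map $\bar u:Y\to\RR^d$ which restricts to an arclength-preserving homeomorphism from $\partial Y$ to $\Gamma$.
\end{theorem}

\begin{lemma}\label{homot}
Let $\gamma_0,\gamma_1:[0,\ell]\to\RR^3$ be $L$-Lipschitz curves joined by a Lipschitz homotopy with fixed ends and area at most $a$. For every $\eta>0$ they are joined by a Lipschitz homotopy $H:[0,\ell]\times[0,1]\to\RR^3$ with fixed ends such that
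$$
|\partial_sH|\leq L+\eta,\qquad|\partial_tH|\leq(L+\eta)\ell,\qquad\area(H)\leq a+\eta.
$$
\end{lemma}

\begin{proof}
Append to the given homotopy the two components $\mu s$ and $\mu(1-2t)s(\ell-s)$. For small $\mu>0$, the two curves become $(L+\eta)$-Lipschitz and form a Jordan curve in $\RR^5$, which bounds a disc of area at most $a+\eta$. Apply Theorem \ref{LW}, and lift the curves to $c_0,c_1:[0,\ell]\to\partial Y$.

Let $\sigma_s:[0,1]\to Y$ be the geodesic from $c_0(s)$ to $c_1(s)$. Set $\bar H(s,t):=\sigma_s(t)$, and let $H$ be the projection of $\bar u\circ\bar H$ to $\RR^3$. The bounds on the derivatives follow from the convexity of the metric of $Y$. By the area formula \cite{Ki},
$$
\area(H)\leq\int_Y\#\bar H^{-1}(z)\,d\mathcal H^2(z)<+\infty.
$$
It suffices to show that a point $z$ with two preimages has infinitely many, since such points then form a null set.

For $0<s<\ell$ the geodesic $\sigma_s$ is injective. So we may suppose that $z$ lies on $\sigma_s$ and $\sigma_{s'}$ with $s<s'$. Let $s<s''<s'$, and suppose that $\sigma_{s''}$ avoids $z$. By uniqueness of geodesics, it misses one of the two parts into which $z$ cuts $\sigma_s$. It likewise misses one of the two parts of $\sigma_{s'}$. These two parts form a path whose ends are separated on $\partial Y$ by the ends of $\sigma_{s''}$. In a disc, such a path must meet $\sigma_{s''}$, a contradiction. Hence $z$ lies on every $\sigma_{s''}$.
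\end{proof}

\subsection{Trees in discs of small area}
Let $D\subset\RR^2$ be a closed polygonal disc, let $v\in C^\infty(\RR^2;\RR^3)$, and set $a:=\int_DJ(\nabla v)$. Measure a path by the length of its image under $v$. Let $d$ be the resulting pseudo-distance on $D$, computed with polygonal paths. For a polygonal tree $T\subset D$, let $d_T$ be the length along $T$.

\begin{lemma}\label{tree}
Let $x_1,\dots,x_k\in\partial D$ be distinct, and let $\eta>0$. There is a polygonal tree $T\subset D$ with $T\cap\partial D=\{x_1,\dots,x_k\}$ and
$$
d_T\leq d+k\,(2\sqrt{2a}+4\eta)\quad\hbox{on }T\times T.
$$
\end{lemma}

\begin{proof}
Start from $\{x_1\}$, and suppose that a tree $T$ has been built for $x_1,\dots,x_{k-1}$. Join $x_k$ to a point $y\in T$ by a simple polygonal arc $\alpha$ of length at most $d(x_k,T)+\eta$. We may take $\alpha$ disjoint from $T\cup\partial D$ except at its ends. Every subarc of $\alpha$ is minimizing up to $\eta$. For $q\in\alpha$, the subarc from $q$ to $y$ has length at most $d(q,T)+\eta$. So we need only estimate the new distance between $q\in\alpha$ and $z\in T$.

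Let $\beta$ be a path from $q$ to $z$ of length at most $d(q,z)+\eta$, and let $R:=d(y,\beta)$. Consider the Lipschitz map
$$
F:=\big(d(y,\cdot),\,d(T,\cdot)\big):D\to\RR^2.
$$
Each component satisfies $|\nabla F_i\cdot e|\leq|\nabla v\,e|$ for all $e$, a.e.\ in $D$. Hence $|\det\nabla F|\leq J(\nabla v)$.

Form a loop by following $\alpha$ from $y$ to $q$, then $\beta$, then $T$ from $z$ to $y$. On these three parts we have respectively $F_1-F_2\leq\eta$, $F_1\geq R$ and $F_2=0$. If $R>\eta$, the image of the loop therefore winds once around each point of the triangle $\{F_1-F_2>\eta,\ F_1<R,\ F_2>0\}$. So $F(D)$ contains this triangle, and $(R-\eta)^2/2\leq a$. In all cases $R\leq\sqrt{2a}+\eta$.

Using the point of $\beta$ nearest to $y$, we obtain $d(q,y)+d(y,z)\leq d(q,z)+\eta+2R$. The length from $q$ to $z$ in $T\cup\alpha$ is at most $d(q,y)+\eta+d_T(y,z)$. Thus the error increases by at most $2R+2\eta\leq2\sqrt{2a}+4\eta$.
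\end{proof}

\end{document}
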